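\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hopf}{\mathfrak{h}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ep}{\varepsilon}
\newcommand{\capa}{\operatorname{cap}}
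\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Cut}{\operatorname{Cut}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{Conformal Capacity of Links and \\ Energy Minimality of the Higher Hopf Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Hopf fibration of $S^n$ with $n \geq 5$, including the quaternionic and octonionic ones, minimizes the Korevaar--Schoen $p$-energy among maps with nonzero Hopf invariant for all $p \geq n$. This range of exponents is sharp. The minimizer is unique up to isometries and, when $p = n$, M\"obius transformations. For the quaternionic and octonionic fibrations, minimality was previously known for the Lipschitz constant.

The main step is to determine the least conformal capacity of a link in every dimension $n \geq 5$. We show that two compact subsets of $S^n$ carrying linked cycles have at least the capacity of a pair of orthogonal great spheres of the corresponding dimensions, and we analyze the case of equality. This is the higher-dimensional form of a conjecture of Gehring, Martin and Palka on linked curves in $S^3$.

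Both results rest on a localization theorem, proved by Gromov's method of convex partitions. After a single M\"obius transformation, the volume of the sphere can be decomposed into weighted geodesic segments issuing from either component of the link.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation} \label{sec:motivation}

The Hopf map $S^3 \to S^2$, and the link formed by two of its antipodal fibres, are the extremal objects for several geometric problems. We recall four of them.
\begin{enumerate}[(i)]
\item (\emph{Lipschitz constant}.) The Hopf map has the least Lipschitz constant in its homotopy class, by a theorem of DeTurck--Gluck--Storm~\cite{DGS}.
\item (\emph{Energy}.) It minimizes $\int |du|^p$ in its homotopy class for every $p \geq 3$. Rivi\`ere~\cite{Ri} proved this for $p \geq 4$ and conjectured it for the conformally invariant exponent $p = 3$. The conjecture was recently proved by Wang--Zhang~\cite{WZ}.
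\item (\emph{Cross energy}.) The standard Hopf link minimizes the M\"obius cross energy among non-split links, by Agol--Marques--Neves~\cite{AMN}.
\item (\emph{Conformal capacity}.) Gehring, Martin and Palka conjectured that the standard Hopf link has the least conformal capacity among pairs of linked curves; see~\cite{GMP, GP}. Guerra--Prywes~\cite{GP} proved this for curves separated by a M\"obius image of the Clifford torus, which shows that the standard link is a local minimizer.
\end{enumerate}

The classical Hopf map is the first of the Hopf fibrations $\hopf \colon S^n \to M$, whose fibres are great $a$-spheres:
\begin{center}
\begin{tabular}{|l|c|c|c|} \hline
Type & $n$ & $a$ & $M$ \\ \hline
Complex & $2j+1$ & $1$ & $\mathbb{CP}^j$ \\
Quaternionic & $4j+3$ & $3$ & $\mathbb{HP}^j$ \\
Octonionic & $15$ & $7$ & $S^8$ \\ \hline
\end{tabular}
\end{center}
Property (i) is proved in~\cite{DGS} for all of these. It is natural to ask whether the supremum of the derivative can be replaced by an integral norm, down to the conformal exponent $p = n$. To our knowledge, no such result was available for the quaternionic or octonionic fibrations for any finite $p$. Likewise, the question in (iv) makes sense for linked cycles of dimensions $a$ and $b$ in $S^{a+b+1}$, where the expected minimizer is a pair of orthogonal great spheres.

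\textbf{We prove the analogue of (iv) in all dimensions $n \geq 5$, and we deduce the analogue of (ii), for the Korevaar--Schoen energy, for every Hopf fibration with $n \geq 5$.}

Let $\sigma$ be the uniform probability measure on $S^n$. Up to normalization, the \emph{Korevaar--Schoen $p$-energy}~\cite{KS} of a map $u \in W^{1,p}(S^n; M)$ is
\begin{equation} \label{eq:KS}
\cE_p(u) = \int_{S^n} \fint_{\{v \in T_x S^n \,:\, |v| = 1\}} |du_x(v)|^p \, dv \, d\sigma(x).
\end{equation}
The \emph{conformal capacity} of two disjoint compact sets $E, F \subset S^n$ is
\[
\capa(E,F) = \inf \Big\{ \int_{S^n} |\nabla f|^n \, d\mathrm{vol} \ : \ f \in C^1(S^n), \ f|_E = 0, \ f|_F = 1 \Big\}.
\]
Both $\cE_n$ and $\capa$ are invariant under M\"obius transformations of $S^n$.

\subsection{Methods and main results} \label{sec:results}

\textbf{Methods.} The proof of (ii) in~\cite{WZ} applies a sharp curl--Sobolev inequality to the pullback of the area form; see also~\cite{Zh} for related inequalities. An extremal of constant length for that inequality must be an eigenform of $\ast d$. For $\hopf \colon S^7 \to S^4$, however, the Hodge dual of $\hopf^* \mathrm{vol}$ is the product of the three vertical $1$-forms, and this is not an eigenform.

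We work instead with linked fibres, as in~\cite{DGS}. The $n$-energy of a map is an average, over points $y \in M$, of Dirichlet integrals of test functions for the capacity between the preimages of $y$ and of its cut locus. A sharp capacity bound therefore gives a sharp energy bound.

To bound the capacity, we reduce to one dimension by the convex partition method from Gromov's waist theorem~\cite{Gr}, as developed by Memarian~\cite{Me} and Klartag~\cite{Kl}. Partitions into a prime number of pieces, parametrized by configuration spaces as in~\cite{KHA, BLZ}, allow us to treat arbitrary nonzero linking numbers. In the waist theorem one is free to choose a fibre of a map. Here the two sets are prescribed, and the free parameters come from the M\"obius group, in the tradition of Hersch~\cite{He} and of~\cite{AMN}. Modulo rotations this group has dimension $n+1$, which is exactly the sum of the codimensions of the two cycles.

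\textbf{Main results.} Let $a, b \geq 1$ with $a + b = n - 1$. We say that disjoint compact sets $E, F \subset S^n$ are \emph{$(a,b)$-linked} if, for every $\ep > 0$, there exist a prime $q$ and disjoint simplicial cycles modulo $q$, of dimensions $a$ and $b$, which lie in the $\ep$-neighborhoods of $E$ and $F$ respectively and have nonzero linking number modulo $q$. This holds, for example, if $E$ and $F$ are continuous images of closed oriented manifolds of these dimensions with nonzero integer linking number. The \emph{standard link} is
\[
S^a = S^n \cap (\R^{a+1} \times \{0\}), \qquad S^b = S^n \cap (\{0\} \times \R^{b+1}).
\]

The first result holds in all dimensions. We state it informally here.

\textbf{Theorem~\ref{thm:localization}.} (Conformal localization.)
\emph{If $E$ and $F$ are $(a,b)$-linked, then there is a M\"obius transformation $g$ with both of the following properties.
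\begin{enumerate}[(a)]
\item The measure $\sigma$ is a mixture of geodesic segments of length at most $\pi/2$ that start on $g(E)$ and carry densities proportional to $\cos^a t \, \sin^b t$.
\item The same holds for $g(F)$, with $a$ and $b$ interchanged.
\end{enumerate}}

Combining this with an inequality on a single segment gives the capacity bound.

\textbf{Theorem~\ref{thm:capacity}.} (Least capacity of a link.)
\emph{Let $n \geq 5$. If $E$ and $F$ are $(a,b)$-linked, then
\[
\capa(E,F) \ \geq \ \capa(S^a, S^b) = |S^a| \, |S^b| \Big( \int_0^{\pi/2} (\cos^a t \, \sin^b t)^{-\frac{1}{n-1}} \, dt \Big)^{1-n}.
\]
If equality holds, then $S^a \subset g(E)$ and $S^b \subset g(F)$ for some M\"obius transformation $g$.}

We give $M$ the metric for which $\hopf$ is a Riemannian submersion from the unit sphere. The Hopf invariant of a map $S^n \to M$ is recalled in \S\ref{sec:hopf-prelim}. It is nonzero for maps homotopic to $\hopf$.

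\textbf{Theorem~\ref{thm:hopf}.} (Minimality of Hopf fibrations.)
\emph{Let $\hopf \colon S^n \to M$ be a Hopf fibration with $n \geq 5$, and let $n \leq p < \infty$. Every continuous $u \in W^{1,p}(S^n; M)$ with nonzero Hopf invariant satisfies
\[
\cE_p(u) \geq \cE_p(\hopf).
\]
Equality holds exactly when $u = \iota \circ \hopf \circ g$, where $\iota$ is an isometry of $M$, and $g$ is a M\"obius transformation if $p = n$ and an isometry if $p > n$. For $1 \leq p < n$, the infimum of $\cE_p$ in the homotopy class of $\hopf$ is zero.}

In particular $\int \|du\|^n \, d\sigma \geq 1$, where $\|du\|$ is the operator norm (Corollary~\ref{cor:operator}). This contains the Lipschitz bound of~\cite{DGS} for these fibrations.

\begin{rmk} \label{rmk:scope}
We point out two limitations.
\begin{enumerate}[(i)]
\item Our proof of Theorem~\ref{thm:capacity} does not cover $n = 3$ or $n = 4$, so it does not prove the original conjecture for curves in $S^3$. See Remark~\ref{rmk:low-dim}.
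\item If both are normalized to equal $1$ at $\hopf$, then for $p \geq 2$ the energy $\cE_p$ is at least the Hilbert--Schmidt energy $\int |du|^p$, and the two agree on horizontally conformal maps. We do not prove that the higher Hopf fibrations minimize the Hilbert--Schmidt energy. For $n = 3$ that stronger statement is the theorem of~\cite{WZ}, so together with Theorem~\ref{thm:hopf} it shows that \emph{every} Hopf fibration in the table minimizes $\cE_p$ in its homotopy class for $p \geq n$.
\end{enumerate}
\end{rmk}

\subsection{Organization and notation}

In \S\ref{sec:radial} we study measures that decompose into segments, and show that they arise as limits of thin convex cones. In \S\ref{sec:localization} we prove the localization theorem. We apply it to capacity in \S\ref{sec:capacity} and to Hopf fibrations in \S\ref{sec:hopf}. Appendix~\ref{sec:appendix} states the results from convexity and topology that we quote.

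The following notation is fixed throughout.
\begin{itemize}
\item For $0 \leq t \leq \pi/2$ we set
\[
w(t) = \frac{|S^a| \, |S^b|}{|S^n|} \cos^a t \, \sin^b t, \qquad m(t) = \int_0^t w, \qquad R(t) = \int_0^t w^{-\frac{1}{n-1}}, \qquad R_* = R(\pi/2).
\]
We have $m(\pi/2) = 1$, and $R_* < \infty$ because $a, b < n-1$.
\item We write $\rho = \dist(\cdot, S^a) = \frac{\pi}{2} - \dist(\cdot, S^b)$. The distribution of $\rho$ under $\sigma$ is $w(t) \, dt$.
\item The open $t$-neighborhood of $X \subset S^n$ is $U_t(X)$. The open unit ball of $\R^{n+1}$ is $\B$.
\item We let $\cP$ be the space of probability measures on $S^n$ with the Wasserstein distance $W_1$. It is compact, and $W_1$ is jointly convex and induces weak convergence.
\item We let $\cK$ be the set of closed convex cones in $\R^{n+1}$ with nonempty interior, including $\R^{n+1}$ itself. We abbreviate $\sigma(K \cap S^n)$ to $\sigma(K)$, and we give $\cK$ the metric $\sigma(K \triangle K')$. The normalized restriction of $\sigma$ to $K$ is $\sigma_K \in \cP$. It depends continuously on $K$.
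\end{itemize}

\section{Radial measures and convex cones} \label{sec:radial}

The purpose of this section is to partition the sphere into convex cells, each of which is nearly a mixture of segments issuing from one point, and to choose that point continuously.

\subsection{Definition and basic properties}

\begin{defn} \label{defn:radial}
A \emph{needle} is a triple $\gamma = (c,v,T)$, where $c, v \in S^n$ are orthogonal and $0 \leq T \leq \pi/2$. We call $c$ its \emph{base point} and write $\gamma(t) = c \cos t + v \sin t$. For $T > 0$, let $\mu_\gamma \in \cP$ be the image under $\gamma$ of the measure $m(T)^{-1} w(t) \, dt$ on $[0,T]$. For $T = 0$, let $\mu_\gamma = \delta_c$.

A measure $\mu \in \cP$ is \emph{$a$-radial over} a compact set $X \subset S^n$ if
\[
\mu = \int \mu_\gamma \, d\Pi(\gamma)
\]
for some probability measure $\Pi$ on the needles with base point in $X$. We define \emph{$b$-radial} in the same way, with $a$ and $b$ interchanged in the weight $w$.
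\end{defn}

\begin{lemma} \label{lemma:basic}
The following hold.
\begin{enumerate}[(a)]
\item If $\mu_j \to \mu$, and $\mu_j$ is $a$-radial over a compact subset of $U_{\ep_j}(X)$ with $\ep_j \to 0$, then $\mu$ is $a$-radial over $X$.
\item If $\mu$ is $a$-radial over $X$, then $\mu(U_t(X)) \geq m(t)$ for $0 < t \leq \pi/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The space of needles is compact and $\gamma \mapsto \mu_\gamma$ is continuous. Hence (a) follows by taking a weak limit of the measures $\Pi_j$. For (b), a needle based in $X$ gives $U_t(X)$ mass $1$ if $T \leq t$, and mass at least $m(t)/m(T) \geq m(t)$ otherwise.
\end{proof}

\subsection{The set of centers}

A \emph{center} of $\mu \in \cP$ is a point $c$ such that $\mu$ is $a$-radial over $\{c\}$. Let $\Gamma_\mu$ be the set of centers of $\mu$, and put
\[
\Gamma = \{ (\mu, c) : c \in \Gamma_\mu \}, \qquad \cM = \{ \mu : \Gamma_\mu \neq \varnothing \}.
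\]
Both $\Gamma$ and $\cM$ are compact by Lemma~\ref{lemma:basic}(a).

\begin{lemma} \label{lemma:criterion}
A point $c \in S^n$ is a center of $\mu$ if and only if $\langle c, x \rangle > 0$ for $\mu$-almost every $x$, and
\begin{equation} \label{eq:criterion}
\int \big( n \langle c, x \rangle \phi - \langle c, \nabla \phi \rangle \big) \, d\mu \ \geq \ a \int \frac{\phi}{\langle c, x \rangle} \, d\mu \qquad \text{for all nonnegative } \phi \in C^1(S^n).
\end{equation}
\end{lemma}
\begin{proof}
Write $x = c \cos t + v \sin t$, with $v$ in the unit sphere $S$ of $c^\perp$. Since $n = a + b + 1$, we have
\begin{equation} \label{eq:polar}
n \langle c, x \rangle \phi - \langle c, \nabla \phi \rangle - \frac{a \phi}{\langle c, x \rangle} = \sin t \, \partial_t \phi + \Big( n \cos t - \frac{a}{\cos t} \Big) \phi = \frac{1}{w} \, \partial_t ( w \sin t \, \phi ).
\end{equation}
For a needle based at $c$, the integral of~\eqref{eq:polar} against $\mu_\gamma$ is $w(T) \sin T \, \phi(\gamma(T)) / m(T)$ if $T > 0$, and $(b+1)\phi(c)$ if $T = 0$. Both are nonnegative, and $\mu_\gamma$ is carried by the open hemisphere about $c$. Integrating over needles proves necessity.

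Conversely, write $\mu = \mu(\{c\}) \delta_c + \mu'$, where $\mu'$ is a measure on $(0, \pi/2) \times S$, and let $\nu = \mu'/w$. Taking $\phi = \psi/(w \sin t)$ in~\eqref{eq:criterion} gives $\int \partial_t \psi \, d\nu \geq 0$ for all compactly supported $\psi \geq 0$. Thus $\kappa = -\partial_t \nu$ is a nonnegative Radon measure. For each continuous $\chi \geq 0$ on $S$, the $t$-marginal of $\chi \nu$ therefore has a nonnegative nonincreasing density. The limit of this density at $\pi/2$ is a positive linear functional of $\chi$, which we use to extend $\kappa$ to $\{\pi/2\} \times S$. The density is then $\int_{(t, \pi/2] \times S} \chi \, d\kappa$ for almost every $t$. By Fubini's theorem,
\[
\mu' = \int m(T) \, \mu_{(c,v,T)} \, d\kappa(T,v),
\]
so $c$ is a center of $\mu$.
\end{proof}

\begin{cor} \label{cor:convex}
If $c$ is a convex combination of points of $\Gamma_\mu$, then $c \neq 0$ and $c/|c| \in \Gamma_\mu$.
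\end{cor}
\begin{proof}
We have $\langle c, x \rangle > 0$ almost everywhere, so $c \neq 0$. The left side of~\eqref{eq:criterion} is linear in $c$ and the right side is convex, so~\eqref{eq:criterion} holds for $c$. Replacing $c$ by $c/|c|$ multiplies the nonnegative left side by $1/|c| \geq 1$ and the right side by $|c| \leq 1$.
\end{proof}

This convexity lets us choose approximate centers continuously, by the argument of Cellina~\cite{Ce}.

\begin{prop} \label{prop:selection}
For every $\ep > 0$ there exist a continuous map $\zeta \colon \cP \to \overline{\B}$ and an open set $\cU \supset \cM$ with the following property. For each $\mu \in \cU$ we have $|\zeta(\mu)| = 1$, and there is $(\mu', c') \in \Gamma$ with
\[
W_1(\mu, \mu') < \ep, \qquad |\zeta(\mu) - c'| < \ep.
\]
\end{prop}
\begin{proof}
Let $\mu \in \cM$. By Corollary~\ref{cor:convex}, the convex hull of $\Gamma_\mu$ has a convex open neighborhood $O_\mu \subset \R^{n+1} \setminus \{0\}$ whose radial projection lies within distance less than $\ep$ of $\Gamma_\mu$. Since $\Gamma$ is compact, there is $r_\mu \in (0, \ep)$ such that $\Gamma_\nu \subset O_\mu$ whenever $W_1(\mu, \nu) < 2 r_\mu$.

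Cover $\cM$ by finitely many balls $B(\mu_i; r_{\mu_i})$ and pick $c_i \in \Gamma_{\mu_i}$. Choose continuous functions $\chi_i \geq 0$ supported in these balls, whose sum is at most $1$ and equals $1$ on an open set $\cU \supset \cM$.

Suppose $\sum \chi_j(\mu) > 0$. Among the indices $j$ with $\chi_j(\mu) > 0$, let $i$ have the largest radius. For each such $j$ we have $W_1(\mu_i, \mu_j) < 2 r_{\mu_i}$, so $c_j \in O_{\mu_i}$. Hence $\sum \chi_j(\mu) c_j$ is nonzero, and its direction is within $\ep$ of $\Gamma_{\mu_i}$. The map
\[
\zeta = \Big( \sum \chi_j \Big) \frac{\sum \chi_j c_j}{\big| \sum \chi_j c_j \big|},
\]
extended by zero, has the required properties with $\mu' = \mu_i$.
\end{proof}

\subsection{Flat limits of convex cones}

The next lemma is a form of the estimate for ``pancakes'' in~\cite{Gr, Me}. As in those papers, the distinguished point is a maximum of the density.

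\begin{lemma} \label{lemma:flat}
Let $K_j \in \cK$. Suppose that $\sigma_{K_j} \to \mu$, and that $K_j \cap \overline{\B}$ converges in the Hausdorff distance to a set of dimension at most $b+2$. Then $\mu \in \cM$.
\end{lemma}
\begin{proof}
In polar coordinates, the normalized Lebesgue measure on $K_j \cap \overline{\B}$ is $(n+1) r^n dr \otimes \sigma_{K_j}$. These measures converge to $\nu = (n+1) r^n dr \otimes \mu$. By Theorem~\ref{thm:borell}, the support of $\nu$ is convex, so it equals $K \cap \overline{\B}$ for a closed convex cone $K$. This cone spans a subspace $V$ of dimension $l + 1$, where $0 \leq l \leq b+1$.

By the same theorem, $\nu$ has density $h^{n-l}$ on $V$, with $h$ positive and concave on the relative interior of the support. The product form of $\nu$ shows that $h$ is homogeneous of degree one. Extend $h$ by homogeneity and closure to an upper semicontinuous concave function on $K$, and set $h = 0$ outside $K$. Then $\mu$ has density proportional to $h^{n-l}$ on the $l$-sphere $S^n \cap V$.

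Let $c$ maximize $h$ on $K \cap S^n$. For $x \in K$ and $s > 0$ we have
\[
h(c) + s \, h(x) \leq h(c + s x) \leq h(c) \, |c + s x|.
\]
Letting $s \to 0$ gives $h(x) \leq h(c) \langle c, x \rangle$. In particular, $\mu$ is carried by the open hemisphere about $c$. If $l = 0$, then $\mu = \delta_c$ and we are done.

Suppose $l \geq 1$, and let $v \in V$ be a unit vector orthogonal to $c$. The function $r \mapsto h(c + r v)$ is concave on the interval $\{ r \geq 0 : c + r v \in K \}$ and is largest at $r = 0$. It is therefore nonincreasing on $[0, \infty)$. In polar coordinates about $c$, the density of $\mu$ with respect to $dt \, dv$ is proportional to
\[
h(c + v \tan t)^{n-l} \cos^{n-l} t \, \sin^{l-1} t = \Big[ h(c + v \tan t)^{n-l} (\cot t)^{b+1-l} \Big] \cos^a t \, \sin^b t.
\]
The factor in brackets is nonincreasing in $t$, because $l \leq b+1$. Writing it as the integral of the indicator functions of its superlevel sets expresses $\mu$ as a mixture of needles based at $c$.
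\end{proof}

\subsection{Equipartitions}

Let $q$ be a prime and let $L \subset \R^{n+1}$ be a linear subspace. Let $\Conf(L,q)$ be the space of $q$-tuples $\bv = (v_1, \ldots, v_q)$ of distinct points of $L$. The convex cones
\[
C_j(\bv) = \{ x \in \R^{n+1} : \langle x, v_j \rangle \geq \langle x, v_i \rangle \text{ for all } i \}, \qquad j = 1, \ldots, q,
\]
cover $\R^{n+1}$, overlap in null sets, and are invariant under translation by $L^\perp$. Their indicator functions depend continuously on $\bv$ in $L^1(\sigma)$.

\begin{defn}
An \emph{$L$-equipartition} of $K \in \cK$ is a family of cones $K \cap C_j(\bv)$, each of measure $\sigma(K)/q$. An \emph{equipartition along $L_1, \ldots, L_N$} is obtained by starting from $\R^{n+1}$ and, at the $i$th step, replacing every cone by one of its $L_i$-equipartitions. The resulting $q^N$ cones are its \emph{cells}.
\end{defn}

Note that $\sigma$ is the average of $\sigma_K$ over the cells $K$. Note also that $b + 3 \leq n+1$, because $a \geq 1$.

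\begin{prop} \label{prop:thin}
Let $\cU \supset \cM$ be open. There exist subspaces $L_1, \ldots, L_N$ of dimension $b+3$ such that, for every prime $q$, every cell $K$ of every equipartition along $L_1, \ldots, L_N$ satisfies $\sigma_K \in \cU$.
\end{prop}
\begin{proof}
Fix a countable dense subset of the Grassmannian of $(b+3)$-planes. Let $L_1, L_2, \ldots$ be a sequence in which each member of this subset occurs in arbitrarily long consecutive runs. Suppose that for every $N$ there is a cell $K_N$ of an equipartition along $L_1, \ldots, L_N$ with $\sigma_{K_N} \notin \cU$. Pass to a subsequence along which $\sigma_{K_N}$ converges and $D_N = K_N \cap \overline{\B}$ converges to a convex set $D$. By Lemma~\ref{lemma:flat} we have $\dim D \geq b+3$.

Choose $L$ in the dense subset so that the orthogonal projection of $D$ to $L$ has nonempty interior. There is then $r \in (0,1]$ such that, for large $N$, the projection of $D_N$ contains a closed ball of radius $r$. Let $x \in D_N$ project to its center.

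Choose a run $L_{i+1} = \cdots = L_{i+s} = L$ with $2^{-s} < (r/2)^{n+1}$, and take $N \geq i + s$ large. Let $K' \supset K''$ be the ancestors of $K_N$ after $i$ and $i+s$ steps, and let $D' \supset D''$ be their intersections with $\overline{\B}$. Then $K'' = K' \cap C$, where $C$ is invariant under $L^\perp$ and contains $D_N$. The set $x + \frac{r}{2}(D' - x)$ lies in $D'$ by convexity, and it projects into the ball above. Hence it lies in $D''$. Comparing volumes gives $q^{-s} \geq (r/2)^{n+1}$, a contradiction.
\end{proof}

\section{Conformal localization} \label{sec:localization}

\subsection{Overview}

The goal of this section is the following result.

\begin{thm}[Conformal localization] \label{thm:localization}
Let $a, b \geq 1$ and let $E, F \subset S^{a+b+1}$ be $(a,b)$-linked. There is a M\"obius transformation $g$ such that $\sigma$ is $a$-radial over $g(E)$ and $b$-radial over $g(F)$.
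\end{thm}

In view of \S\ref{sec:radial}, we need an equipartition whose cells all have their centers near $g(E)$, and a second one for $g(F)$. Asking that one center lie on an $a$-cycle imposes $b+1$ conditions. In \S\ref{sec:splitting} we show that, in a cohomological sense, the number of conditions stays equal to $b+1$ when a cone is split. In \S\ref{sec:simultaneous} we use the linking number to satisfy all $(b+1) + (a+1)$ conditions at once.

We regard $\B$ as the Klein model of hyperbolic space. Its geodesics are straight segments, and its isometries act on $S^n$ as the M\"obius group. For $\xi \in \B$, let $g_\xi$ be the hyperbolic translation along the line through $0$ and $\xi$ that sends $0$ to $\xi$. It depends continuously on $\xi$, and $g_\xi^{-1} = g_{-\xi}$.

Cohomology has coefficients in $\F_q$. For $Z$ closed in $X$ we write $H^*(X|Z) = H^*(X, X \setminus Z)$, and we call $Z$ the \emph{support}. Supports can be enlarged, and a cup product is supported in the intersection of the supports of its factors.

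\subsection{The splitting step} \label{sec:splitting}

Let $\cS = \B \times \cK$. We write $\pr$ for the projection to $\B$ from $\cS$ or from any product with $\cS$. Fix a closed set $Y \subset \B$ and a class $z \in H^k(\B|Y)$, where $k \geq 1$.

\begin{defn}
A closed set $G \subset Y \times \cK$ is \emph{essential} if $\pr^* z \in H^k(\cS | Y \times \cK)$ lies in the image of $H^k(\cS|G)$.
\end{defn}

\begin{lemma} \label{lemma:splitting}
Let $G$ be essential and let $L \subset \R^{n+1}$ have dimension $k+2$. There is an essential set $G'$ such that, for each $(\xi, K) \in G'$, the cone $K$ has an $L$-equipartition $K_1, \ldots, K_q$ with $(\xi, K_j) \in G$ for all $j$.
\end{lemma}
\begin{proof}
The cyclic group $\Z_q$ acts by permuting coordinates on $\Conf(L,q)$ and on $W = \{ t \in \R^q : \sum t_j = 0 \}$, and it acts trivially on $\cS$. Let $e \in H^{q-1}(B\Z_q)$ be the Euler class of $W$. By Theorem~\ref{thm:config}, the class $e^{k+1}$ is nonzero on $\Conf(L,q)/\Z_q$. Hence there exist a compact invariant set $Q \subset \Conf(L,q)$ and a class
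\[
\alpha \in H_{(k+1)(q-1)}(\overline{Q}), \qquad \overline{Q} = Q/\Z_q, \qquad \text{with } \langle e^{k+1}, \alpha \rangle \neq 0.
\]

\textbf{Step One: The set $G'$.} Define an equivariant map $\cS \times Q \to W$ by
\[
(\xi, K, \bv) \mapsto \Big( \frac{\sigma(K \cap C_j(\bv))}{\sigma(K)} - \frac{1}{q} \Big)_{j = 1, \ldots, q}.
\]
Let $Z$ be its zero set, and let $\Theta \in H^{q-1}_{\Z_q}(\cS \times Q | Z)$ be the pullback of the Thom class of $W$. When its support is forgotten, $\Theta$ becomes $e$.

On the open set $O \supset Z$ where all the cones $K \cap C_j(\bv)$ have positive measure, there is a continuous equivariant map
\[
s \colon O \to \cS^q, \qquad s(\xi, K, \bv) = \big( (\xi, K \cap C_j(\bv)) \big)_{j = 1, \ldots, q}.
\]
The set $Z' = Z \cap s^{-1}(G^q)$ is closed in $Z$, and hence in $\cS \times Q$. Let $G'$ be its projection to $\cS$. This set is closed because $Q$ is compact. It lies in $Y \times \cK$ and has the stated equipartition property. It remains to show that it is essential.

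\textbf{Step Two: A class supported in $G'$.} Choose $\omega \in H^k(\cS|G)$ mapping to $\pr^* z$, and let $P(\omega) \in H^{qk}_{\Z_q}(\cS^q | G^q)$ be its external power, as in Theorem~\ref{thm:power}. By excision,
\begin{equation} \label{eq:product}
\Theta \cup s^* P(\omega) \in H^{qk + q - 1}_{\Z_q}(O | Z') \cong H^{qk + q - 1}_{\Z_q}(\cS \times Q | Z').
\end{equation}
The action on $Q$ is free, so after enlarging the support we may view this as a class in $H^*(\cS \times \overline{Q} | G' \times \overline{Q})$. Since $qk + q - 1 = k + (k+1)(q-1)$, its slant product with $\alpha$ is a class $\omega' \in H^k(\cS|G')$.

\textbf{Step Three: The image of $\omega'$.} All components of $s$ have the same coordinate $\xi$. That is, $\pr^q \circ s = \Delta \circ \pr$, where $\Delta \colon \B \to \B^q$ is the diagonal. By naturality of $P$, enlarging the support of~\eqref{eq:product} to $Z \cap \pr^{-1}(Y)$ therefore gives $\Theta \cup \pr^* \Delta^* P(z)$. Enlarging it further to $Y \times \cK \times Q$ gives $e \cup \pr^* \Delta^* P(z)$.

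In the slant product of this class with $\alpha$, only the component of $\Delta^* P(z)$ in $H^{k(q-1)}(B\Z_q) \otimes H^k(\B|Y)$ contributes. By Theorem~\ref{thm:power}, this component is $\lambda \, e^k \otimes z$ with $\lambda \neq 0$. Thus $\omega'$ maps to
\[
\pm \lambda \, \langle e^{k+1}, \alpha \rangle \, \pr^* z \in H^k(\cS | Y \times \cK).
\]
The coefficient is nonzero in $\F_q$, so $G'$ is essential.
\end{proof}

\subsection{Simultaneous equipartitions} \label{sec:simultaneous}

We use the same letter for a simplicial cycle in $S^n$ and for its support. For such a cycle $A$, let $\widehat{A} = \{ t x : 0 \leq t < 1, \ x \in A \} \subset \B$.

\begin{prop} \label{prop:simultaneous}
Let $A$ and $A'$ be disjoint cycles modulo $q$, of dimensions $a$ and $b$, with nonzero linking number. Let $\eta, \eta' \colon \cK \to \B$ be continuous maps with relatively compact images. Let $L_1, \ldots, L_N$ have dimension $b+3$, and let $L_1', \ldots, L_{N'}'$ have dimension $a+3$. Then there exist $\xi \in \B$ and equipartitions along these two lists such that
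\[
g_\xi(\eta(K)) \in \widehat{A}, \qquad g_\xi(\eta'(K')) \in \widehat{A'}
\]
for all cells $K$ of the first equipartition and all cells $K'$ of the second.
\end{prop}
\begin{proof}
The cones $\widehat{A}$ and $\widehat{A'}$ are locally finite cycles in $\B$. Let $z \in H^{b+1}(\B | \widehat{A})$ and $z' \in H^{a+1}(\B | \widehat{A'})$ be their Poincar\'e duals. The cones meet only at the origin, and their intersection number is the linking number up to sign. Hence
\begin{equation} \label{eq:cup}
z \cup z' \neq 0 \quad \text{in } H^{n+1}(\B | \{0\}) \cong \F_q.
\end{equation}
Choose $d_0$ so that the images of $\eta$ and $\eta'$ lie within hyperbolic distance $d_0$ of the origin. Let $Y$ and $Y'$ be the closed hyperbolic $d_0$-neighborhoods of the two cones. Since $A$ and $A'$ are disjoint and compact, $Y \cap Y'$ lies in a compact ball $D \subset \B$ centered at the origin.

We apply \S\ref{sec:splitting} with $k = b+1$ to the image of $z$ in $H^k(\B|Y)$. For $0 \leq t \leq 1$, the point $g_\xi(t \, \eta(K))$ is within hyperbolic distance $d_0$ of $\xi$. Thus $(\xi, K) \mapsto g_\xi(t \, \eta(K))$ is a homotopy of maps of pairs
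\[
\big( \cS, (\B \setminus Y) \times \cK \big) \to \big( \B, \B \setminus \widehat{A} \big),
\]
which equals $\pr$ at $t = 0$. Pulling back $z$ at $t = 1$ shows that $\{ (\xi, K) : g_\xi(\eta(K)) \in \widehat{A} \}$ is essential.

Apply Lemma~\ref{lemma:splitting} successively with $L_N, L_{N-1}, \ldots, L_1$, and then restrict to the slice $K = \R^{n+1}$. We obtain a closed set $G_0 \subset Y$ such that the first equipartition exists for every $\xi \in G_0$, and a class $\omega \in H^{b+1}(\B | G_0)$ that agrees with $z$ in $H^{b+1}(\B|Y)$. In the same way we obtain $G_0' \subset Y'$ and $\omega'$.

The classes $\omega \cup \omega'$ and $z \cup z'$ have the same image in $H^{n+1}(\B|D) \cong H^{n+1}(\B|\{0\})$. This image is nonzero by~\eqref{eq:cup}. Since $\omega \cup \omega'$ is supported in $G_0 \cap G_0'$, this intersection is nonempty.
\end{proof}

\subsection{Passage to the limit}

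\begin{proof}[Proof of Theorem~\ref{thm:localization}]
Fix $\ep \in (0,1)$, and choose linked cycles $A \subset U_\ep(E)$ and $A' \subset U_\ep(F)$ modulo some prime. Let $\zeta$ and $\cU$ be given by Proposition~\ref{prop:selection}, let $L_1, \ldots, L_N$ be given by Proposition~\ref{prop:thin}, and set
\[
\eta(K) = (1 - \ep) \, \zeta(\sigma_K).
\]
Define $\eta'$ and $L_1', \ldots, L_{N'}'$ in the same way with $a$ and $b$ interchanged. Proposition~\ref{prop:simultaneous} provides a point $\xi = \xi_\ep$ and two equipartitions.

Let $K$ be a cell of the first. Then $x = \eta(K)$ has norm $1 - \ep$, and it lies on a straight segment from $-\xi$ to a point of $g_{-\xi}(A)$. One endpoint $y$ of this segment satisfies $\langle y - x, x \rangle \geq 0$, and so
\[
|y - x|^2 \leq |y|^2 - |x|^2 \leq 2 \ep.
\]
By Proposition~\ref{prop:selection}, $\sigma_K$ is within $\ep$ of a measure having a center in
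\[
X_\ep = \big\{ c \in S^n : \dist_{\R^{n+1}} \big( c, \, g_{-\xi}(A) \cup \{-\xi\} \big) \leq \sqrt{2\ep} + 2\ep \big\}.
\]
Averaging over the cells, we find that $\sigma$ is within $\ep$ of a measure that is $a$-radial over $X_\ep$. The same holds for the set $X_\ep'$ built from $A'$, with $b$ in place of $a$.

Now let $\ep \to 0$ along a sequence for which $\xi_\ep \to \xi_0 \in \overline{\B}$. Suppose that $\xi_0 \in S^n$. Since $E$ and $F$ are disjoint, we may assume by symmetry that $\xi_0 \notin E$. The maps $g_{-\xi_\ep}$ converge to the constant $-\xi_0$ locally uniformly on $S^n \setminus \{\xi_0\}$, so the sets $X_\ep$ shrink to $\{-\xi_0\}$. By Lemma~\ref{lemma:basic}, $\sigma$ is then $a$-radial over a point and hence carried by a hemisphere, which is absurd.

Therefore $\xi_0 \in \B$, and $g_{-\xi_\ep}$ converges uniformly to $g = g_{-\xi_0}$. For small $\ep$, the point $-\xi_\ep$ is too far from $S^n$ to contribute to $X_\ep$ or $X_\ep'$. Lemma~\ref{lemma:basic}(a) now gives both conclusions.
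\end{proof}

\section{The capacity of a link} \label{sec:capacity}

\textbf{Note.} From now on we assume that $n \geq 5$, that is, $a + b \geq 4$.

\subsection{An inequality on a needle}

We split a test function at the level that $R \circ \rho$ takes on $\{ \rho = \pi/4 \}$. Set
\[
\tau = R(\pi/4), \qquad \Lambda = (n-1) \, w(\pi/4)^{-\frac{n}{n-1}}, \qquad C_0 = \tau + \Lambda \, m(\pi/4).
\]
The constant $\Lambda$ serves as a Lagrange multiplier for the volume below this level. The next lemma is the only place where we use $n \geq 5$.

\begin{lemma} \label{lemma:numerical}
We have $C_0 < \Lambda$.
\end{lemma}
\begin{proof}
We must show that $\tau < \Lambda (1 - m(\pi/4))$. The normalizing constant in $w$ cancels, and the inequality becomes
\[
\int_0^{\pi/4} (\cos^a t \, \sin^b t)^{-\frac{1}{n-1}} \, dt < (n-1) \, 2^{n/2} \int_0^{\pi/4} \sin^a t \, \cos^b t \, dt.
\]
Substituting $r = \tan t$, the left side equals $\int_0^1 r^{-b/(n-1)} (1 + r^2)^{-1/2} \, dr$, which is less than $(n-1)/a$. So it suffices to show that
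\[
J(a,b) := a \, 2^{(a+b+1)/2} \int_0^{\pi/4} \sin^a t \, \cos^b t \, dt \geq 1.
\]
Since $\sqrt{2} \cos t \geq 1$ on $[0, \pi/4]$, the quantity $J(a,b)$ increases with $b$. All cases with $a + b \geq 4$ therefore follow from
\[
J(a,1) = \frac{\sqrt{2} \, a}{a+1} > 1 \ \text{ for } a \geq 3, \qquad J(2,2) = \frac{\pi}{2\sqrt{2}} > 1, \qquad J(1,3) = \frac{3}{2\sqrt{2}} > 1. \qedhere
\]
\end{proof}

\begin{lemma} \label{lemma:Phi}
The function $\Phi(s) = \tau^n R(s)^{1-n} + \Lambda \, m(s)$ satisfies $\Phi \geq C_0$ on $(0, \pi/2]$, with equality only at $s = \pi/4$.
\end{lemma}
\begin{proof}
Let $\beta = w^{1/(n-1)}$. It is a multiple of a weighted geometric mean of $\cos t$ and $\sin t$, so it is concave. The derivative $(R\beta)' = 1 + R\beta'$ is positive as long as $\beta' \geq 0$, and is strictly decreasing afterwards. Since $R\beta$ vanishes at both ends of $[0, \pi/2]$, it first strictly increases and then strictly decreases. Now
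\[
\Phi' = w \, \big( \Lambda - (n-1) \tau^n (R\beta)^{-n} \big)
\]
has the same sign as $R\beta - (R\beta)(\pi/4)$. Hence there are $s_1 \leq s_2$, one of which is $\pi/4$, such that $\Phi$ strictly decreases on $(0, s_1]$, strictly increases on $[s_1, s_2]$, and strictly decreases on $[s_2, \pi/2]$. By Lemma~\ref{lemma:numerical},
\[
\Phi(\pi/2) > \Lambda > C_0 = \Phi(\pi/4).
\]
This forces $\pi/4 = s_1 < s_2$, and the result follows.
\end{proof}

\begin{prop} \label{prop:needle}
Let $0 < T \leq \pi/2$. Let $\phi$ be absolutely continuous on $[0,T]$ with $\phi(0) = 0$, and let $\psi \geq |\phi'|$ almost everywhere. Then
\begin{equation} \label{eq:needle}
\frac{1}{m(T)} \int_{\{\phi < \tau\}} (\psi^n + \Lambda) \, w \, dt \ \geq \ C_0.
\end{equation}
If equality holds, then $T = \pi/2$, we have $\phi = R$ and $\psi = R'$ almost everywhere on $[0, \pi/4]$, and $\phi \geq \tau$ on $[\pi/4, \pi/2]$.
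\end{prop}
\begin{proof}
If $\phi < \tau$ on all of $[0,T]$, then the left side is at least $\Lambda > C_0$. Otherwise, let $s$ be the first time at which $\phi = \tau$. By H\"older's inequality,
\[
\tau^n \leq \Big( \int_0^s \psi \, dt \Big)^n \leq R(s)^{n-1} \int_0^s \psi^n w \, dt.
\]
So the integral in~\eqref{eq:needle} is at least $\Phi(s) \geq C_0$, while $m(T) \leq 1$. Equality requires $T = \pi/2$ and $s = \pi/4$. It also requires that $\phi' = \psi$ be proportional to $R'$ on $[0,s]$, and that $\{ t > s : \phi(t) < \tau \}$ be null. Since $\phi(s) = R(s)$, this gives the last assertion.
\end{proof}

\begin{rmk} \label{rmk:low-dim}
Lemma~\ref{lemma:numerical} fails for $(a,b) = (1,1)$ and $(a,b) = (1,2)$. In these cases $\phi \equiv 0$ violates~\eqref{eq:needle}. This is why dimensions $3$ and $4$ are excluded, although Theorem~\ref{thm:localization} holds there.
\end{rmk}

\subsection{The sharp inequality}

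Let $\cA(E,F)$ be the closure in $W^{1,n}(S^n)$ of the set of $C^1$ functions that equal $0$ on $E$ and $R_*$ on $F$. By truncation and mollification, it contains every continuous $W^{1,n}$ function $S^n \to [0, R_*]$ with these values on $E$ and $F$.

\begin{prop} \label{prop:functional}
Let $E$ and $F$ be $(a,b)$-linked, and let $f \in \cA(E,F)$.
\begin{enumerate}[(a)]
\item We have $\int |\nabla f|^n \, d\sigma \geq R_*$.
\item If equality holds, then there is a M\"obius transformation $g$ such that $f = R \circ \rho \circ g$ almost everywhere, $S^a \subset g(E)$ and $S^b \subset g(F)$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) By Theorem~\ref{thm:localization} and conformal invariance, we may assume that $\sigma$ is $a$-radial over $E$ and $b$-radial over $F$. Write $\sigma = \int \mu_\gamma \, d\Pi$, with base points in $E$.

Fix Borel representatives of $f$ and $\nabla f$. Choose $C^1$ functions $f_j$ as in the definition of $\cA(E,F)$ with $\sum_j \| f_j - f \|_{W^{1,n}}^n < \infty$. Then, for $\Pi$-almost every $\gamma$, we have $f_j \to f$ and $\nabla f_j \to \nabla f$ in $L^n(\mu_\gamma)$. We claim that each such needle satisfies
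\begin{equation} \label{eq:each-needle}
\int_{\{f < \tau\}} \big( |\nabla f|^n + \Lambda \big) \, d\mu_\gamma \geq C_0.
\end{equation}
If $T = 0$, then $f$ vanishes at the base point, and the left side is at least $\Lambda > C_0$. If $T > 0$, then the derivatives $(f_j \circ \gamma)'$ converge in $L^n(w \, dt)$, and hence in $L^1(0,T)$ because $R_* < \infty$. So $f \circ \gamma$ agrees almost everywhere with an absolutely continuous function $\phi$ with $\phi(0) = 0$ and $|\phi'| \leq |\nabla f| \circ \gamma$. Proposition~\ref{prop:needle} then gives~\eqref{eq:each-needle}. Integrating over needles, we obtain
\begin{equation} \label{eq:E-side}
\int_{\{f < \tau\}} \big( |\nabla f|^n + \Lambda \big) \, d\sigma \geq \tau + \Lambda \, m(\pi/4).
\end{equation}
Now apply the same argument to $R_* - f$ and the needles based in $F$. Interchanging $a$ and $b$ replaces $w(t)$ by $w(\pi/2 - t)$. This leaves $\Lambda$ unchanged and replaces $\tau$ by $R_* - \tau$. Thus
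\begin{equation} \label{eq:F-side}
\int_{\{f > \tau\}} \big( |\nabla f|^n + \Lambda \big) \, d\sigma \geq R_* - \tau + \Lambda \big( 1 - m(\pi/4) \big).
\end{equation}
Adding~\eqref{eq:E-side} and~\eqref{eq:F-side} gives
\[
\int |\nabla f|^n \, d\sigma \geq R_* + \Lambda \, \sigma(\{ f = \tau \}).
\]

(b) In the case of equality, $\{ f = \tau \}$ is null, and almost every needle of both decompositions realizes equality in Proposition~\ref{prop:needle}. Consequently,
\[
0 < f < R_* \quad \text{and} \quad |\nabla f| = R' \big( R^{-1}(f) \big) \qquad \text{$\sigma$-almost everywhere}.
\]
The function $R^{-1}$ is $C^1$ on $[0, R_*]$, so $r = R^{-1} \circ f$ lies in $W^{1,n}$ and satisfies $|\nabla r| = 1$ almost everywhere. We take its $1$-Lipschitz representative. On almost every needle based in $E$ we have $r(\gamma(t)) = t$ for $0 \leq t \leq \pi/4$, and a similar statement holds for $F$. Hence $\sigma$ is $a$-radial over $X$ and $b$-radial over $X'$, where
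\[
X = E \cap \{ r = 0 \}, \qquad X' = F \cap \{ r = \pi/2 \}.
\]
Since $r$ is $1$-Lipschitz, $X'$ is contained in the polar set
\[
X^\circ = \{ y \in S^n : \langle x, y \rangle \leq 0 \text{ for all } x \in X \}.
\]
For $0 < t < \pi/2$, the sets $U_t(X^\circ)$ and $U_{\pi/2 - t}(X)$ are disjoint. Applying Lemma~\ref{lemma:basic}(b) to both decompositions, we get
\begin{equation} \label{eq:squeeze}
\sigma(U_t(S^b)) \leq \sigma(U_t(X')) \leq \sigma(U_t(X^\circ)) \leq 1 - m(\pi/2 - t) = \sigma(U_t(S^b)).
\end{equation}
The set $X^\circ$ is the intersection of $S^n$ with a convex cone. If this cone has dimension $l + 1$, then $\sigma(U_t(X^\circ))$ is at least a constant times $t^{n-l}$ for small $t$. So~\eqref{eq:squeeze} forces $l \leq b$, and $X'$ lies in a great $b$-sphere. A proper closed subset of that sphere would violate the first inequality in~\eqref{eq:squeeze} for small $t$. Thus $X'$ is a great $b$-sphere, and by symmetry $X$ is a great $a$-sphere.

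These spheres are orthogonal because $X' \subset X^\circ$. After an isometry we may assume that $X = S^a$ and $X' = S^b$. The Lipschitz bound then gives $r \leq \rho$ and $\pi/2 - r \leq \pi/2 - \rho$, so $r = \rho$.
\end{proof}

\begin{thm}[Least capacity of a link] \label{thm:capacity}
Let $n \geq 5$ and let $E, F \subset S^n$ be $(a,b)$-linked. Then
\[
\capa(E,F) \geq \capa(S^a, S^b) = |S^n| \, R_*^{1-n}.
\]
If equality holds, then $S^a \subset g(E)$ and $S^b \subset g(F)$ for some M\"obius transformation $g$. In particular, among linked pairs of closed connected submanifolds of dimensions $a$ and $b$, the minimizers are exactly the M\"obius images of the standard link.
\end{thm}
\begin{proof}
By definition, $\capa(E,F)$ is $|S^n| R_*^{-n}$ times the infimum of $\int |\nabla f|^n \, d\sigma$ over $\cA(E,F)$. Proposition~\ref{prop:functional}(a) gives the lower bound. The standard link attains it, since
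\[
\int |\nabla (R \circ \rho)|^n \, d\sigma = \int_0^{\pi/2} w^{-\frac{n}{n-1}} \, w \, dt = R_*.
\]
A minimizing sequence can be truncated to take values in $[0, R_*]$, and $\cA(E,F)$ is closed and convex, so the infimum is attained. The statement about equality now follows from Proposition~\ref{prop:functional}(b), and the last statement from invariance of domain.
\end{proof}

\section{Hopf fibrations} \label{sec:hopf}

\subsection{Preliminaries} \label{sec:hopf-prelim}

Let $\hopf \colon S^n \to M$ be a Hopf fibration with $a$-dimensional fibres, so that $\dim M = b+1$. We recall some standard facts. The space $M$ is simply connected and two-point homogeneous, and its diameter and injectivity radius both equal $\pi/2$. The cut locus $\Cut(y)$ of a point $y$ is a projective hyperplane of codimension $a + 1$, which is a single point when $M$ is a sphere. The distance from $\hopf(x)$ to $y$ equals the distance from $x$ to the great sphere $\hopf^{-1}(y)$. Hence, in polar coordinates $(t, \theta)$ about any point of $M$, the normalized volume measure is
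\begin{equation} \label{eq:volume}
dy = w(t) \, dt \, d\theta,
\end{equation}
where $d\theta$ is the uniform probability measure on the unit tangent sphere.

If $u \colon S^n \to M$ is smooth and transverse to $y$ and to $\Cut(y)$, then their preimages are disjoint closed oriented submanifolds of dimensions $a$ and $b$. Their linking number is the \emph{Hopf invariant} of $u$. By the usual cobordism argument it depends, up to sign, only on the homotopy class of $u$, so it is defined for continuous maps. It equals $\pm 1$ for $\hopf$, and it is the classical Hopf invariant when $M$ is a sphere.

\begin{lemma} \label{lemma:linked}
If $u$ is continuous with nonzero Hopf invariant, then $u^{-1}(y)$ and $u^{-1}(\Cut(y))$ are $(a,b)$-linked for every $y \in M$.
\end{lemma}
\begin{proof}
Approximate $u$ uniformly by smooth transverse maps. Their preimages eventually lie in any given neighborhoods of the two sets, and they are linked modulo any prime that does not divide the Hopf invariant.
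\end{proof}

\begin{lemma} \label{lemma:adjoint}
For $u \in W^{1,p}(S^n; M)$ we have
\[
\frac{\cE_p(u)}{\cE_p(\hopf)} = \int_{S^n} \int |du_x^* \, \theta|^p \, d\theta \, d\sigma(x),
\]
where $du_x^*$ is the adjoint of $du_x$ and $\theta$ ranges over the unit sphere of $T_{u(x)} M$.
\end{lemma}
\begin{proof}
Let $A \colon \R^n \to \R^{b+1}$ be linear, and let $Z$ and $Z'$ be standard Gaussian vectors in $\R^n$ and $\R^{b+1}$. By the singular value decomposition, $|AZ|$ and $|A^* Z'|$ have the same distribution. Hence the spherical averages of $|Av|^p$ and $|A^* \theta|^p$ differ by a factor that depends only on $n$, $b$ and $p$. Since $d\hopf^*$ is an isometric injection, this factor is $\cE_p(\hopf)$.
\end{proof}

\subsection{An averaging identity for the conformal energy}

Let $u \in W^{1,n}(S^n; M)$ be continuous. For $y \in M$, define
\[
r_y = \dist(u(\cdot), y), \qquad f_y = R \circ r_y, \qquad I(y) = \int_{\{ 0 < r_y < \pi/2 \}} |\nabla f_y|^n \, d\sigma.
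\]
If $y = \exp_{u(x)}(t\theta)$ with $0 < t < \pi/2$, then the chain rule gives
\begin{equation} \label{eq:chain}
|\nabla r_y(x)| = |du_x^* \, \theta|, \qquad |\nabla f_y(x)|^n = w(t)^{-\frac{n}{n-1}} \, |du_x^* \, \theta|^n.
\end{equation}

\begin{prop} \label{prop:average}
The following hold.
\begin{enumerate}[(a)]
\item The function $I \colon M \to [0, \infty]$ is lower semicontinuous, and
\[
\int_M I(y) \, dy = R_* \, \frac{\cE_n(u)}{\cE_n(\hopf)}.
\]
\item If $u$ has nonzero Hopf invariant, then $I(y) \geq R_*$ for all $y$. If $I(y) = R_*$, then $r_y = \rho \circ g_y$ for some M\"obius transformation $g_y$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) For fixed $x$, the second expression in~\eqref{eq:chain} is nonnegative and continuous in $y$ on the open set where $0 < t < \pi/2$. Its extension by zero is lower semicontinuous, and so is $I$ by Fatou's lemma. By~\eqref{eq:volume}, the integral of this expression over $y$ is
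\[
\int_0^{\pi/2} w^{-\frac{n}{n-1}} \, w \, dt \int |du_x^* \, \theta|^n \, d\theta = R_* \int |du_x^* \, \theta|^n \, d\theta.
\]
Now integrate over $x$ and use Lemma~\ref{lemma:adjoint}.

(b) We may assume that $I(y) < \infty$. The truncations of $f_y$ to $[\delta, R_* - \delta]$ are Lipschitz functions of $u$, and their $n$-Dirichlet integrals increase to $I(y)$ as $\delta \to 0$. Thus $f_y \in W^{1,n}$ and $\int |\nabla f_y|^n \, d\sigma = I(y)$. The function $f_y$ is continuous, and it equals $0$ on $u^{-1}(y)$ and $R_*$ on $u^{-1}(\Cut(y))$. Both claims now follow from Lemma~\ref{lemma:linked} and Proposition~\ref{prop:functional}.
\end{proof}

\subsection{Minimality and uniqueness}

For uniqueness we use the theorem of Escobales~\cite{Es} and Ranjan~\cite{Ra}: a Riemannian submersion from the unit sphere $S^n$, whose fibres are connected and totally geodesic of dimension strictly between $0$ and $n$, is a Hopf fibration up to isometries of the domain and the base.

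\begin{thm}[Minimality of Hopf fibrations] \label{thm:hopf}
Let $\hopf \colon S^n \to M$ be a Hopf fibration with $n \geq 5$.
\begin{enumerate}[(a)]
\item If $n \leq p < \infty$ and $u \in W^{1,p}(S^n; M)$ is continuous with nonzero Hopf invariant, then $\cE_p(u) \geq \cE_p(\hopf)$.
\item Equality holds in (a) if and only if $u = \iota \circ \hopf \circ g$, where $\iota$ is an isometry of $M$, and $g$ is a M\"obius transformation if $p = n$ and an isometry if $p > n$.
\item If $1 \leq p < n$, then the infimum of $\cE_p$ in the homotopy class of $\hopf$ is zero.
\end{enumerate}
\end{thm}
\begin{proof}
(a) The case $p = n$ follows from Proposition~\ref{prop:average}. For $p > n$, Lemma~\ref{lemma:adjoint} and Jensen's inequality give
\begin{equation} \label{eq:jensen}
\frac{\cE_p(u)}{\cE_p(\hopf)} \geq \Big( \frac{\cE_n(u)}{\cE_n(\hopf)} \Big)^{p/n} \geq 1.
\end{equation}

(b) The listed maps give equality by invariance. Conversely, suppose first that $p = n$ and equality holds. By Proposition~\ref{prop:average}, we have $I = R_*$ almost everywhere, and hence everywhere by lower semicontinuity. So $r_y = \rho \circ g_y$ for every $y$. Near any point of $M$, the distances to $b+1$ suitable points at distance $\pi/4$ form a coordinate system. Since $\rho$ is smooth on $\{ 0 < \rho < \pi/2 \}$, it follows that $u$ is smooth.

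Let $\lambda_y \colon S^n \to (0, \infty)$ be the conformal factor of $g_y$. It equals $|\nabla r_y|$ on the dense set $\{ 0 < r_y < \pi/2 \}$, so it does not depend on the choice of $g_y$. We claim that it is continuous in $y$. If $y_j \to y$, then $r_{y_j} \to r_y$ uniformly. A divergent sequence of M\"obius transformations has a subsequence that converges to a constant away from one point. Since $r_y$ is continuous and nonconstant, the sequence $g_{y_j}$ is therefore precompact. Each of its limits $g$ satisfies $\rho \circ g = r_y$, and so has conformal factor $\lambda_y$. This proves the claim.

Fix $x \in S^n$. By~\eqref{eq:chain},
\[
\lambda_{\exp_{u(x)}(t\theta)}(x) = |du_x^* \, \theta| \qquad \text{for all unit $\theta$ and all } 0 < t < \pi/2.
\]
The right side does not depend on $t$, and letting $t \to 0$ shows that it equals $\lambda_{u(x)}(x)$. Thus $\lambda_y(x) = \lambda_{u(x)}(x)$ for a dense set of $y$, and hence for all $y$.

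All the maps $g_y$ therefore have the same conformal factor. After precomposing $u$ with the inverse of one of them, we may assume that every $g_y$ is an isometry. Then $du_x^*$ is an isometric injection for all $x$, so $u$ is a Riemannian submersion. Its fibres $g_y^{-1}(S^a)$ are great $a$-spheres. The theorem of Escobales and Ranjan gives the conclusion.

If $p > n$, equality in~\eqref{eq:jensen} implies equality for the exponent $n$, and it also implies $|du^* \theta| \equiv 1$. Hence $u = \iota \circ \hopf \circ g$, where $g$ has conformal factor $1$.

(c) If $g$ has conformal factor $\lambda$, then $\cE_p(\hopf \circ g) = \cE_p(\hopf) \int \lambda^p \, d\sigma$. For $g = g_\xi$ with $\xi$ tending to a point of $S^n$, we have $\lambda \to 0$ almost everywhere while $\int \lambda^n \, d\sigma = 1$. So $\int \lambda^p \, d\sigma \to 0$.
\end{proof}

\begin{cor} \label{cor:operator}
Let $n \geq 5$ and let $u \in W^{1,n}(S^n; M)$ be continuous with nonzero Hopf invariant. Then $\int \|du\|^n \, d\sigma \geq 1$. In particular, if a metric in the round conformal class admits a $1$-Lipschitz map to $M$ with nonzero Hopf invariant, then its volume is at least $|S^n|$.
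\end{cor}
\begin{proof}
Since $|du^* \theta| \leq \|du\|$, the first statement follows from Lemma~\ref{lemma:adjoint} and Theorem~\ref{thm:hopf}. If $u$ is $1$-Lipschitz for the metric $\lambda^2 g_{\mathrm{round}}$, then $\|du\| \leq \lambda$, which gives the second.
\end{proof}

\appendix

\section{Results from convexity and topology} \label{sec:appendix}

We state here the three published results used in \S\ref{sec:radial} and \S\ref{sec:localization}.

By the Brunn--Minkowski inequality, normalized Lebesgue measure on a convex body in $\R^{n+1}$ is $\frac{1}{n+1}$-concave. Borell showed that this class of measures is weakly closed and characterized its members. We need the following consequence.

\begin{thm}[Borell~\cite{Bo1, Bo2}] \label{thm:borell}
Let $\nu$ be a weak limit of normalized Lebesgue measures on convex bodies in $\overline{\B} \subset \R^{n+1}$. Then the support of $\nu$ is convex. If it has dimension $d$ with $1 \leq d \leq n$, then $\nu$ has density $h^{n+1-d}$ with respect to Lebesgue measure on its affine hull, where $h$ is positive and concave on the relative interior of the support.
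\end{thm}

Let $q$ be a prime, and take coefficients in $\F_q$. The Euler class $e \in H^{q-1}(B\Z_q)$ of the reduced regular representation $W$ is not nilpotent, so $e^j$ generates $H^{j(q-1)}(B\Z_q)$ for every $j$.

\begin{thm}[Cohen~\cite{Co}; see Blagojevi\'c--L\"uck--Ziegler~\cite{BLZ}] \label{thm:config}
For $d \geq 2$, the natural map
\[
H^j(B\Z_q) \to H^j \big( \Conf(\R^d, q)/\Z_q \big)
\]
is injective for $j \leq (d-1)(q-1)$.
\end{thm}

When $q = 2$, which suffices for odd linking numbers and hence for the homotopy class of $\hopf$, the quotient is homotopy equivalent to $\mathbb{RP}^{d-1}$ and the statement is elementary.

\begin{thm}[{Steenrod; see~\cite[Chapter VII]{SE} and~\cite[\S 4.L]{Ha}}] \label{thm:power}
For $Z$ closed in $X$ there is an external power operation
\[
P \colon H^k(X|Z) \to H^{qk}_{\Z_q}(X^q | Z^q),
\]
natural for maps of the pairs $(X, X \setminus Z)$. If $\Delta \colon X \to X^q$ is the diagonal, then the component of
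\[
\Delta^* P(z) \in H^*(B\Z_q) \otimes H^*(X|Z)
\]
in bidegree $(k(q-1), k)$ is $\lambda \, e^k \otimes z$, where $\lambda \in \F_q \setminus \{0\}$ depends only on $k$ and $q$.
\end{thm}

The last assertion expresses the fact that the zeroth Steenrod operation is the identity. The references treat cell complexes. The form above follows by cellular approximation, because $X^q \setminus Z^q$ is the union of the $q$ open sets in which one coordinate lies outside $Z$.

\begin{thebibliography}{99}

\bibitem{AMN} I. Agol, F. C. Marques, and A. Neves, \emph{Min-max theory and the energy of links}, J. Amer. Math. Soc. \textbf{29} (2016), 561--578.

\bibitem{BLZ} P. V. M. Blagojevi\'c, W. L\"uck, and G. M. Ziegler, \emph{Equivariant topology of configuration spaces}, J. Topol. \textbf{8} (2015), 414--456.

\bibitem{Bo1} C. Borell, \emph{Convex measures on locally convex spaces}, Ark. Mat. \textbf{12} (1974), 239--252.

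\bibitem{Bo2} C. Borell, \emph{Convex set functions in $d$-space}, Period. Math. Hungar. \textbf{6} (1975), 111--136.

\bibitem{Ce} A. Cellina, \emph{Approximation of set valued functions and fixed point theorems}, Ann. Mat. Pura Appl. \textbf{82} (1969), 17--24.

\bibitem{Co} F. R. Cohen, \emph{The homology of $\mathcal{C}_{n+1}$-spaces, $n \geq 0$}, in The Homology of Iterated Loop Spaces, Lecture Notes in Math. 533, Springer, 1976.

\bibitem{DGS} D. DeTurck, H. Gluck, and P. Storm, \emph{Lipschitz minimality of Hopf fibrations and Hopf vector fields}, Algebr. Geom. Topol. \textbf{13} (2013), 1369--1412.

\bibitem{Es} R. H. Escobales, \emph{Riemannian submersions with totally geodesic fibers}, J. Differential Geom. \textbf{10} (1975), 253--276.

\bibitem{GMP} F. W. Gehring, G. J. Martin, and B. P. Palka, \emph{An Introduction to the Theory of Higher-Dimensional Quasiconformal Mappings}, Math. Surveys Monogr. 216, Amer. Math. Soc., 2017.

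\bibitem{Gr} M. Gromov, \emph{Isoperimetry of waists and concentration of maps}, Geom. Funct. Anal. \textbf{13} (2003), 178--215.

\bibitem{GP} A. Guerra and E. Prywes, \emph{On the optimal conformal capacity of linked curves}, arXiv:2305.17015.

\bibitem{Ha} A. Hatcher, \emph{Algebraic Topology}, Cambridge Univ. Press, 2002.

\bibitem{He} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{270} (1970), A1645--A1648.

\bibitem{KHA} R. Karasev, A. Hubard, and B. Aronov, \emph{Convex equipartitions: the spicy chicken theorem}, Geom. Dedicata \textbf{170} (2014), 263--279.

\bibitem{Kl} B. Klartag, \emph{Convex geometry and waist inequalities}, Geom. Funct. Anal. \textbf{27} (2017), 130--164.

\bibitem{KS} N. J. Korevaar and R. M. Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. \textbf{1} (1993), 561--659.

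\bibitem{Me} Y. Memarian, \emph{On Gromov's waist of the sphere theorem}, J. Topol. Anal. \textbf{3} (2011), 7--36.

\bibitem{Ra} A. Ranjan, \emph{Riemannian submersions of spheres with totally geodesic fibres}, Osaka J. Math. \textbf{22} (1985), 243--260.

\bibitem{Ri} T. Rivi\`ere, \emph{Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$}, Comm. Anal. Geom. \textbf{6} (1998), 427--483.

\bibitem{SE} N. E. Steenrod and D. B. A. Epstein, \emph{Cohomology Operations}, Ann. of Math. Stud. 50, Princeton Univ. Press, 1962.

\bibitem{WZ} G. Wang and M. Zhang, \emph{The sharp curl-Sobolev inequality}, arXiv:2607.23827.

\bibitem{Zh} M. Zhang, \emph{The sharp Chern--Simons--Sobolev inequality and its variants}, arXiv:2610.29769.

\end{thebibliography}

\end{document}
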